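\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Ex}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\title{Nonadiabatic couplings and fully developed quantum chaos\\
with a single vibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
An electronic system of $N$ sites with a constant transfer matrix element is
coupled to one harmonic vibration. The Hamiltonian contains no randomness.
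For $N=2$ it is the dimer in which Schanz and Esser found only an incipience
of quantum chaos. We consider high energies in the semiclassical limit with a
fixed Landau--Zener parameter. For each finite $N$ the fluctuations of the
level count stay bounded. As $N\to\infty$, however, all local spectral
statistics are proved to converge to those of the Gaussian orthogonal
ensemble, for every positive value of the parameter, and the site occupations
of almost all eigenstates become uniform. With purely linear vibronic coupling
this holds for most values of $\hbar$. With an arbitrarily small quadratic
coupling no values have to be excluded.
\end{abstract}

\section{Introduction}

The Born--Oppenheimer approximation replaces an electronic system coupled to
one vibration by a family of independent oscillators. Any level repulsion
between their spectra must therefore come from the nonadiabatic couplings.
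Schanz and Esser \cite{SE} followed this effect numerically for two sites.
They saw avoided crossings develop and the Bloch variable lose its value as a
label of the eigenstates. Regular structures nevertheless survived, and the
statistics of the Gaussian orthogonal ensemble (GOE) did not appear. Following
\cite{CCM} they called this incipience of quantum chaos. They suggested that
fully developed fluctuations would require more adiabatic oscillators,
stronger nonlinearity, or both.

Later work has made the regular side of this picture precise. The dimer is
the quantum Rabi model. Its large eigenvalues \cite{BZ}, their fine structure
\cite{R}, their spacing distribution \cite{BNRW,LLSB} and exact constraints on
their number \cite{BL} are now known, and they are far from the GOE.
On the other side, the proofs of local GOE statistics known to us concern
random operators. A recent route to such proofs is the theorem of Bourgade and
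Huang \cite{BH} that loop equations characterize the limiting point process.
It has been applied to random regular graphs \cite{BH,HHW} and, together with
a weak form of quantum ergodicity, to polynomials of Wigner matrices \cite{PW}.

Here we prove that increasing the number of sites is enough, with harmonic
wells and a nonrandom Hamiltonian. We know of no earlier proof of GOE
statistics for a deterministic vibronic system. The spectrum is first reduced
to that of a network of Landau--Zener crossings. This step is of a known type
\cite{CdV}, and we include a proof of the version we need. As for quantum
graphs \cite{KS,BG}, the average over energy then becomes an average over the
phases of the network. The new part is the proof of universality for this
network, whose transition probabilities are fixed numbers. We show that its
eigenvectors equidistribute at a polynomial rate. We then show that
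integration by parts in the phases of a small block of crossings produces the
loop equations. This last step is a rigorous use of the level dynamics of
Pechukas \cite{P}, and it follows the general strategy of \cite{BH,HHW,PW}.

\section{The Model}

On $L^2(\mathbb R;\mathbb C^N)$, $N\ge2$, we consider
\begin{equation}\label{H}
(H\psi)_j=-\frac{\hbar^2}{2}\psi_j''+U_j(q)\psi_j+V\sum_{k\ne j}\psi_k,
\qquad U_j(q)=\eps_j+\frac{\omega_j^2}{2}(q-j)^2 .
\end{equation}
For $N=2$, $\omega_j=1$ and $\eps_j=0$ this is the Hamiltonian of \cite{SE},
up to shifts of $q$ and of the energy. We study the spectrum near an energy
$E$ and assume
\begin{equation}\label{range}
E\ge N^2,\qquad 0\le\eps_j\le\tfrac1{10},\qquad 1\le\omega_j\le1+10^{-4}/E .
\end{equation}
All turning points then lie in $|q|<3\sqrt E$, outside $[0,N+1]$. In
$|q|\le3\sqrt E$ two potentials $U_j,U_k$ cross exactly once, at a point
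$q_{jk}$ within $0.11$ of $(j+k)/2$. Hence each site $j$ meets the other sites
in increasing order as $q$ grows.

The limit $\hbar\to0$ is taken with the coupling parameter
\[
\lambda=\frac{2\pi V^2}{\hbar\sqrt{2E}}\in(0,\infty)
\]
held fixed. Large $\lambda$ means nearly adiabatic motion. With
$p_j=\sqrt{2(E-U_j)}$, the Landau--Zener exponent of the crossing $j<k$ is
\begin{equation}\label{lz}
\lambda_{jk}=\frac{2\pi V^2}{\hbar\,p_j|U_j'-U_k'|}\bigg|_{q_{jk}},
\qquad \frac{\lambda}{2(k-j)}\le\lambda_{jk}\le\frac{2\lambda}{k-j}.
\end{equation}

Symmetries and commensurabilities have to be excluded. We assume that the
crossing energies $U_{jk}=U_j(q_{jk})$, $j<k$, are distinct, and that one of
the following holds.
\begin{itemize}
\item[(L)] Linear coupling: all $\omega_j=1$, and the $\eps_j$ are rationally
independent.
\item[(Q)] Weak quadratic coupling: the $1/\omega_j$ are rationally
independent.
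\end{itemize}
Since $\pi$ is transcendental, $\eps_j=(4\pi)^{-j}$ gives an example of (L).
Likewise $\eps_j=0$, $1/\omega_j=1-10^{-5}N^{-3}(4\pi)^{-j}$ gives an example
of (Q) for $N^3\le E\le2N^3$.

The travel time in the well $j$ from the left turning point to $q$ is
\[
\mathcal T_j(q)=\frac1{\omega_j}\Big(\frac\pi2+
\arcsin\frac{\omega_j(q-j)}{\sqrt{2(E-\eps_j)}}\Big).
\]
Put $\Delta_{jk}=\mathcal T_j(q_{jk})-\mathcal T_k(q_{jk})$ for $j<k$. We call
$E$ \emph{nonresonant} if no nontrivial integer combination of the
$\Delta_{jk}$ is an integer combination of the periods $2\pi/\omega_j$.
All but countably many $E$ are nonresonant. Indeed, $\Delta_{jk}$ is analytic
for $E>U_{jk}$ and has a square root singularity at $U_{jk}$. In a nontrivial
combination the singularity with the largest $U_{jk}$ cannot cancel, so the
combination is a nonconstant analytic function of $E$.

Let $E_n,\psi_n$ be the eigenvalues and normalized eigenstates of $H$. The
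mean level density is $\bar n/\hbar$ with $\bar n=\sum_j1/\omega_j$. Seen from
an energy $E'$, the spectrum rescaled to mean spacing $\pi$ is
\[
\Xi_\hbar(E')=\{\pi\bar n(E_n-E')/\hbar\}_n .
\]
A \emph{local statistic} $X$ is a vaguely continuous function of a point
configuration which depends only on the points in a fixed bounded interval
and is bounded by a polynomial in their number. Examples are the correlation
functions of all orders and the spacing distribution, tested against
continuous functions of compact support. Let $\langle X\rangle_\hbar$ be the
average of $X(\Xi_\hbar(E'))$ over $E'\in I_\hbar=[E,E+\sqrt\hbar\,]$. Let
$\langle X\rangle_{\rm GOE}$ be the mean of $X$ for the bulk limit of the GOE,
which is the process ${\rm Sine}_1$ with mean spacing $\pi$.

In place of the Bloch variable we label the eigenstates by their site
occupations. For $f\in[-1,1]^N$ with mean $\bar f$ let
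$z_n=\sum_jf_j\|(\psi_n)_j\|^2$. The distance from fully developed chaos is
measured by
\[
\mathcal D_N(\hbar)=\big|\langle X\rangle_\hbar-\langle X\rangle_{\rm GOE}\big|
+\frac{1}{\#\{n:E_n\in I_\hbar\}}\sum_{E_n\in I_\hbar}(z_n-\bar f)^2 .
\]

\begin{theorem}
Fix $\lambda\in(0,\infty)$ and a local statistic $X$. For each $N$ choose
parameters as above, a vector $f$ and a nonresonant energy $E$, with
$E/N^2\to\infty$.
\begin{itemize}
\item[(a)] In case {\rm(Q)},
$\displaystyle\lim_{N\to\infty}\limsup_{\hbar\to0}\mathcal D_N(\hbar)=0$.
\item[(b)] In case {\rm(L)},
$\displaystyle\lim_{N\to\infty}\limsup_{K\to\infty}
\frac1K\int_K^{2K}\mathcal D_N(1/y)\,dy=0$.
\item[(c)] For fixed $N$ and $L>0$, and uniformly in $E'\in I_\hbar$, the
number of eigenvalues in $(E',E'+\hbar L]$ differs from $\bar nL$ by at most
$N+o(1)$ as $\hbar\to0$.
\end{itemize}
\end{theorem}

The number variance of the GOE is unbounded as a function of the length of
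the interval. Part (c) therefore shows that the limit $N\to\infty$ is
necessary.

\section{Analysis of the Spectrum and the Eigenstates}

\subsection{Reduction to a network of crossings}

For a crossing $e=(j,k)$, $j<k$, let $t_e=e^{-\lambda_{jk}/2}$ and
$r_e=\sqrt{1-t_e^2}$. Let $G_e$ act on the coordinates $j,k$ of $\mathbb C^N$ by
\[
\begin{pmatrix}t_e&r_ee^{i\varphi_e}\\-r_ee^{-i\varphi_e}&t_e\end{pmatrix}
\]
and trivially on the others. Let $W$ be the product of the $G_e$, applied in
the order $(1,2)$, $(1,3)$, $(2,3)$, $(1,4),\dots$. Disjoint crossings commute.
So any order in which each site meets its partners increasingly gives the same
$W$, and the same amplitudes entering each crossing. For
$\Theta=((\varphi_e),(\theta_j))$ in the torus of all phases put
\begin{equation}\label{F}
F(\Theta)=W^{T}\diag(e^{i\theta_j})\,W .
\end{equation}

In the following lemma $N$ is fixed. The parameter $s$ shifts the energy,
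$\sigma$ is needed for case (L), and $\nu$ for the occupations.

\begin{lemma}\label{reduction}
Let $E'\in I_\hbar$ and let $(s,\sigma,\nu)$ lie in a fixed compact subset of
$\mathbb R^3$. Let $H'$ arise from $H$ on replacing $1/\hbar$ by
$1/\hbar+\sigma$, at fixed $\lambda$, and $\eps_j$ by $\eps_j+\hbar\nu f_j$.
There is a unitary matrix $F_\hbar$, with eigenphases increasing in $s$, such
that $E'+\hbar s$ is an eigenvalue of $H'$ of multiplicity
$\dim\ker(1-F_\hbar)$. Up to conjugation by a diagonal unitary matrix,
\[
F_\hbar=F(\Theta+s\tau+\sigma\tau'+\nu\tau'')+o(1)
\]
uniformly as $\hbar\to0$. Here $\Theta$ depends only on $\hbar$ and $E'$, and
the vectors $\tau,\tau',\tau''$ are fixed. The components of $\tau$ along
$\varphi_{jk}$ and $\theta_j$ are $-\Delta_{jk}$ and $2\pi/\omega_j$. The
component of $\tau'$ along $\theta_j$ is $2\pi(E-\eps_j)/\omega_j$.
\end{lemma}

\begin{proof}
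After multiplication by $(1+\sigma\hbar)^2$, the eigenvalue equation reads
$(H-E')\psi=\hbar(u+o(1))\psi$ on bounded intervals, where $u$ is diagonal
with $u_j=s-\nu f_j+2\sigma(E-U_j)$.

\emph{The interval $[0,N+1]$.} Let $p=\diag(p_j)$, evaluated at $E'$. Write
$\psi=p^{-1/2}(a+b)$ and $\hbar\psi'=ip^{1/2}(a-b)$. If $\mathbf V$ is the
transfer matrix in \eqref{H}, then
\[
a'=\frac i\hbar pa+\frac{p'}{2p}b
-ip^{-1/2}\Big(\frac{\mathbf V}\hbar-u+o(1)\Big)p^{-1/2}(a+b).
\]
The equation for $b$ follows by exchanging $a,b$ and replacing $i$ by $-i$.
The large part of this system is $i/\hbar$ times a real matrix
$\diag(p,-p)+O(\sqrt\hbar)$ which does not depend on $(s,\sigma,\nu)$.

Let $R$ be large. At distance $d\ge R\sqrt\hbar$ from the crossings this
matrix has simple real eigenvalues. It is diagonalized by a matrix
$1+O(\sqrt\hbar/d)$ whose derivative is $O(\sqrt\hbar/d^2)$ and so has
integral $O(1/R)$. The remaining off-diagonal terms couple $a_j$ to $b_j$.
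They are bounded and oscillate at a rate of order $1/\hbar$, so they
contribute $o(1)$. Between crossings the propagator is therefore diagonal and
unitary up to $O(1/R)+o(1)$. Its phases depend on $(s,\sigma,\nu)$ only
through $\pm\int u_j\,dq/p_j$.

Near a crossing put $q=q_{jk}+\sqrt\hbar\,z$ with $|z|\le R$, and remove the
phases $\pm\hbar^{-1}\int p_l\,dq$. The coefficients are then bounded. All of
them tend weakly to zero, except those coupling $a_j$ to $a_k$ and $b_j$ to
$b_k$. (Disjoint pairs crossing at the same point give independent blocks.)
The limit is the Landau--Zener equation on $[-R,R]$. Its propagator is unitary
and independent of $(s,\sigma,\nu)$, and the moduli of its diagonal entries
tend to $t_e$ as $R\to\infty$ \cite{Z}. Let $R\to\infty$ slowly. Up to $o(1)$,
the amplitudes $a$ and $b$ are then propagated by $\mathcal W$ and
$\overline{\mathcal W}$, where $\mathcal W$ is a product of the $G_e$ and of
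diagonal unitary matrices.

\emph{The half line $q\ge N+1$.} The decaying solutions form a space of
dimension $N$ and carry no current. Hence they satisfy $b=R_+a$ at $q=N+1$,
with $R_+$ unitary. Let $\mathcal U$ be the potential matrix of $H'$ and
$\hbar'$ its Planck constant. The derivative of
$\frac12\hbar'^2|\psi'|^2+\ip{\psi}{(E'+\hbar s-\mathcal U)\psi}$ is
$-\ip\psi{\mathcal U'\psi}\le-|\psi|^2$. Integration gives
$\|\psi\|_{L^2}\le C|a|$.

On $[N+1,3\sqrt E]$ the $U_j$ are distinct. So $\mathcal U$ has real
eigenvectors $n_j$ which differ from the coordinate vectors by
$O(\sqrt\hbar)$ in $C^2$. Its eigenvalues are
$\tilde U_j=U_j+\hbar\nu f_j+\hbar w_j+O(\hbar^{3/2})$, with functions $w_j$
independent of $(s,\sigma,\nu)$. Let $\chi_j$ solve the scalar equation with
potential $\tilde U_j$ and decay beyond the turning point. By the Airy
connection formula \cite[Ch.~11]{O} it can be normalized to have $L^2$ norm
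$O(1)$ and amplitudes $e^{\mp i\vartheta_j}+o(1)$ at $N+1$. Here
$\vartheta_j+\pi/4$ is the action from $N+1$ to the turning point, divided by
$\hbar'$.

Cut off in the forbidden region, $\chi_jn_j$ solves the full equation up to
$O(\hbar^{3/2})$ in $L^2$. Green's formula for this function and $\psi$ gives
$b_j=e^{2i\vartheta_j}a_j+o(|a|)$. Thus $R_+$ is diagonal up to $o(1)$. The
phase $\vartheta_j$ depends on $(s,\sigma,\nu)$ through
$\int u_j\,dq/p_j+o(1)$. In the same way $a=R_-b$ at $q=0$ for the solutions
decaying to the left.

\emph{Matching.} The solutions decaying to the right satisfy $b=R_0a$ at
$q=0$, where $R_0=\mathcal W^TR_+\mathcal W+o(1)$ is unitary. Put
$F_\hbar=R_-R_0$. By Green's formula $-iR_0^*\partial_sR_0$ and
$-iR_-^*\partial_sR_-$ are positive multiples of the Gram matrices of the
decaying solutions. So the eigenphases of $F_\hbar$ increase with $s$.
Finally conjugate by a square root of the diagonal approximation of $R_-$, and
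move all diagonal factors to the middle of the product. Then $\theta_j$ is
the phase of a round trip in the well $j$. Up to a constant, $\varphi_{jk}$ is
the phase collected in the well $k$ between the left turning point and
$q_{jk}$, minus that collected in the well $j$. This gives
$\tau,\tau',\tau''$.
\end{proof}

Let $v$ be a unit eigenvector of $F$ with eigenvalue $e^{ix}$. By first order
perturbation theory $\partial_sx$ is the time of a round trip, weighted with
the intensities in the wells. These intensities sum to one at each $q$, so
$\partial_sx>0$. Passing through $[0,N+1]$ takes the time $O(N/\sqrt E)$. Each
excursion to a turning point and back takes $\pi+O(N/\sqrt E)$. We write $f$
also for $\diag(f_j)$. Then, with absolute implied constants,
\begin{equation}\label{speed}
\partial_sx=2\pi+O(N/\sqrt E),\qquad
\partial_\nu x=-\pi\big(\ip v{fv}+\ip{Wv}{fWv}\big)+O(N/\sqrt E).
\end{equation}

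The main work is the following statement about the network.

\begin{proposition}
Let $\Theta$ be uniformly distributed and let the $\lambda_{jk}$ satisfy the
inequalities in \eqref{lz} with fixed $\lambda$. Let $N\to\infty$.
\begin{itemize}
\item[(i)] The configuration $\{Nx/2:e^{ix}\in\operatorname{spec}F\}$
converges in law to ${\rm Sine}_1$. This remains true after conditioning on
events $\mathcal E_N$ which depend only on $(\theta_j)$ and have probability
bounded away from zero.
\item[(ii)] There is $c>0$ such that the unit eigenvectors $v_j$ satisfy, for
all $f\in[-1,1]^N$,
\[
\frac1N\Ex\sum_j\Big(|\ip{v_j}{fv_j}-\bar f|^2+
|\ip{Wv_j}{fWv_j}-\bar f|^2\Big)=O(N^{-c}).
\]
\end{itemize}
\end{proposition}

In its proof, which occupies the next three subsections, $N$ is large and
constants may depend on $\lambda$. An event is \emph{overwhelming} if its
probability is $1-O(N^{-K})$ for every $K$. The coordinate vectors are denoted
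by $\delta_a$. By \eqref{lz},
\begin{equation}\label{r}
\frac c{k-j}\le r_{jk}^2\le\frac C{k-j},\qquad t_{jk}\ge c .
\end{equation}
Conjugating $W$ by a diagonal unitary matrix only shifts the $\varphi_e$. We
may therefore replace \eqref{F} by
\[
F=DS,\qquad S=W^TD'W,
\]
where $D,D'$ are diagonal with independent uniform phases, independent of $W$,
and $DD'=\diag(e^{i\theta_j})$. Given $(\theta_j)$, this changes neither the
law of the spectrum nor that of the moduli of the entries of $v_j$ and $Wv_j$.

\subsection{Mixing in the network}

The first lemma uses the spectral averaging argument of \cite{CGK}.

\begin{lemma}\label{count}
Let $n$ be the number of eigenphases in an arc $I$ and $n_0=N|I|/2\pi$. Then
$\Ex\,n(n-1)\le n_0^2$, and $\Ex\,e^{yn}\le\exp(n_0(e^y-1))$ for $y\ge0$. In
particular the spectrum is almost surely simple.
\end{lemma}

\begin{proof}
For $k\ge1$ the entry $(F^k)_{aa}$ is a polynomial in $D_a$ without constant
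term. Hence the average of $1_I(F)_{aa}$ over $D_a$ is $|I|/2\pi$. Resampling
$D_a$ is a perturbation of rank one and changes $n$ by at most one. Since
$n=\sum_a1_I(F)_{aa}$, we get $\Ex[nh(n)]\le n_0\Ex\,h(n+1)$ for nondecreasing
$h\ge0$. Take $h(n)=(n-1)_+$ for the first claim. For the second take
$h(n)=e^{yn}$ and integrate in $y$.
\end{proof}

Let $W_e$ be the product of the crossings applied before $e$, and put
$\kappa=\min(\lambda/17,1/10)$.

\begin{lemma}\label{small}
With overwhelming probability the following holds for all $a\ge\sqrt N$. We
have $|W_{ba}|\le N^{-\kappa}$ for all $b$, and $|(W_e)_{ba}|\le N^{-\kappa}$
for all $e$ and all $b\ne a$.
\end{lemma}

\begin{proof}
Let $W'$ be $W$ or $W_e$. Compute the row $\delta_b^TW'$ by multiplying from
the last crossing back to the first. Call $(j,a)$ weak if $a-j\ge N^{1/4}$.
The weak crossings contained in $W'$ are consecutive, and in this computation
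they are the last to change the coordinate $a$. Let $\chi$ be the unit row
vector obtained just before them. It is independent of their phases, and
\[
W'_{ba}=\chi_a\prod_jt_{ja}+\sum_j\chi_jr_{ja}e^{i\varphi_{ja}}
\prod_{l<j}t_{la},
\]
where $j$ runs over these crossings. The squared moduli of the terms of the
sum add up to at most $CN^{-1/4}$. By Hoeffding's inequality the sum has
modulus at most $N^{-1/9}$ with overwhelming probability. If $W'$ contains all
weak crossings, then $\prod_jt_{ja}\le CN^{-\lambda/16}$ by \eqref{lz}.
Otherwise $\chi=\delta_b^T$, and $\chi_a=0$ for $b\ne a$.
\end{proof}

One of the two indices of a crossing differs from $a$, the rows of $W_e$ are
unit vectors, and $\sum_er_e^2\le CN\log N$. Hence Lemma~\ref{small} gives
\begin{equation}\label{quartic}
\sum_{a\ge\sqrt N}\ \sum_{e=(j,k)}r_e^2\,
\Ex\,|(W_e)_{ja}|^2|(W_e)_{ka}|^2\le CN^{1-\kappa}.
\end{equation}

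Let $P_e$ be the stochastic matrix which exchanges $j$ and $k$ with
probability $r_e^2$, and let $P$ be the ordered product of the $P_e$. It
describes classical hopping between the wells. Let $M_W$ and $M_S$ be the
matrices of squared moduli of the entries of $W$ and $S$. All these matrices
are doubly stochastic.

\begin{lemma}\label{mix}
If $\sum_jf_j=0$, then $\|Pf\|\le(1-c/\log N)\|f\|$. For every nonrandom
$f\in[-1,1]^N$,
\[
\Ex\|(M_W-P)^Tf\|^2+\Ex\|(M_W-P)f\|^2+\Ex\|(M_S-P^TP)f\|^2\le CN^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
Apply the $P_e$ to $f$ one after another. Let $d_e$ be the difference of the
two coordinates entering $e$. This step lowers the squared norm by
$2r_e^2t_e^2d_e^2$, so
\[
\Sigma:=\sum_er_e^2d_e^2\le C(\|f\|^2-\|Pf\|^2).
\]
The coordinate $j$ stays within $b_j=\sum_{e\ni j}r_e^2|d_e|$ of $f_j$, and
$\sum_jb_j^2\le C\Sigma\log N$ by Cauchy--Schwarz. Using $r_e^2\ge c/N$ we get
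\[
N\|f\|^2=\sum_{j<k}(f_j-f_k)^2\le3\sum_ed_e^2+3N\sum_jb_j^2\le CN\Sigma\log N .
\]
This is the first claim.

The variable $(M_W^Tf)_a=\sum_bf_b|W_{ba}|^2$ has mean $(P^Tf)_a$. Reveal the
phases in order. The martingale increment at $e=(j,k)$ is the interference
term at that crossing, and its modulus is at most
$4r_e|(W_e)_{ja}||(W_e)_{ka}|$. So \eqref{quartic} bounds the first
expectation, the indices $a<\sqrt N$ contributing $O(\sqrt N)$. After the
reflection $j\mapsto N+1-j$ the matrix $W^T$ is a network of the same kind.
This bounds the second expectation.

Finally $(M_Sf)_a=\ip{D'w}{BD'w}$ with $w=W\delta_a$ and
$B=\overline WfW^T$. Its mean over $D'$ is $(M_W^TM_Wf)_a$. Its variance is
$\sum_{b\ne b'}|w_b|^2|w_{b'}|^2|B_{bb'}|^2\le\max_b|w_b|^2$, to which
Lemma~\ref{small} applies. It remains to write
$M_W^TM_Wf-P^TPf=M_W^T(M_W-P)f+(M_W-P)^TPf$.
\end{proof}

\subsection{Equidistribution of the eigenvectors}

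Put
\[
p=\lceil16/\kappa\rceil,\qquad \eta=N^{-1/(40p^2)},\qquad
\rho=\sqrt{1-\eta},\qquad T=(S^{-1}-\rho D)^{-1}.
\]
Then $\|T\|\le2/\eta$. We control the entries of $T$ by a stochastic flow, a
device used for Hermitian resolvents in \cite{SW}.

\begin{lemma}\label{four}
$\Ex\sum_{a,c}|T_{ac}|^4\le CN\eta^{12}$.
\end{lemma}

\begin{proof}
We have $S_{ac}=\sum_bW_{ba}D'_bW_{bc}$. By Lemma~\ref{small} and Hoeffding's
inequality, $|S_{ac}|\le N^{-\kappa/2}$ for all $a$ and all $c\ge\sqrt N$,
with overwhelming probability. Fix such an $S$. Multiply the columns
$c<\sqrt N$ by signs and mix them with a discrete Fourier matrix. By
Hoeffding's inequality some choice of signs gives a unitary matrix $\tilde S$
with all entries of modulus at most $N^{-\kappa/2}$. The rank of $\tilde S-S$
is at most $\sqrt N$.

Let $B_b$ be independent complex Brownian motions with
$d\langle B_b,\bar B_b\rangle=dt$. Put $\sigma_b=1-|Z_b|^2$ and solve
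$dZ_b=\sqrt{\sigma_b}\,dB_b$, $Z_b(0)=0$, stopping $Z_b$ when $|Z_b|=\rho$. By
rotation invariance we may take the final value to be $\rho D_b$. Until then
$e^t\sigma_b$ is a martingale. So $Z_b$ is still running at time $t$ with
probability at most $e^{-t}/\eta$.

With $Z=\diag(Z_b)$, the matrix $\tilde T=(\tilde S^{-1}-Z)^{-1}$ is
holomorphic in the $Z_b$. Hence $d\tilde T=\tilde T\,dZ\,\tilde T$. Take norms
of columns in $\tilde S^{-1}\tilde T=1+Z\tilde T$, and of rows in
$\tilde T\tilde S^{-1}=1+\tilde TZ$. This gives
\begin{equation}\label{ward}
\sum_b\sigma_b|\tilde T_{bc}|^2=\sum_b\sigma_b|\tilde T_{cb}|^2
=1+2\Re(Z_c\tilde T_{cc}).
\end{equation}

Consider $\Psi=\sum_{a,c}\sigma_c|\tilde T_{ac}|^p$ up to the first time at
which an entry of $\tilde T$ has modulus $N^{-\kappa/4}$. Until then
\eqref{ward} is at most $3$. The drift of $\sigma_c$ is nonpositive. The
covariation of $\sigma_c$ with $|\tilde T_{ac}|^p$ has rate at most
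$p\sigma_c|\tilde T_{ac}|^p$. The rest of the It\^o drift of $\Psi$ is at most
\[
\frac{p^2}4\sum_{a,b,c}\sigma_b\sigma_c
|\tilde T_{ac}|^{p-2}|\tilde T_{ab}|^2|\tilde T_{bc}|^2
\le\frac{p^2}4\sum_{a,b,c}\sigma_b\sigma_c
\big(|\tilde T_{ac}|^p+|\tilde T_{ab}|^p\big)|\tilde T_{bc}|^2
\le\frac{3p^2}2\Psi .
\]
Thus the stopped process $e^{-2p^2t}\Psi$ is a supermartingale. Initially
$\Psi\le N^{2-\kappa p/2}$, while $\Psi\ge\eta N^{-\kappa p/4}$ at the
stopping time. Let $e^{-t_0}=\eta^{17}$. The probability of stopping before
$t_0$ is at most $\eta^{-1-34p^2}N^{-2}\le N^{-1}$.

Outside this event
$\sum|\tilde T_{ac}(t_0)|^4\le4N^{1-\kappa/2}\eta^{-2}\le CN\eta^{12}$. The
difference $T-\tilde T(t_0)$ has norm at most $4/\eta$ and mean rank at most
$\sqrt N+N\eta^{16}$. Every matrix $Y$ satisfies
$\sum|Y_{ac}|^4\le\|Y\|^4\operatorname{rank}Y$. This inequality handles the
difference and also the exceptional events.
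\end{proof}

Call a matrix $A$ \emph{admissible} if it depends only on $W$, has norm at
most $2$, and its diagonal $\mathbf a$ satisfies
$\Ex\|\mathbf a-f^0\|^2\le CN^{1-\kappa}$ for some nonrandom
$f^0\in[-2,2]^N$ with sum zero. Let $e^{ix_j},v_j$ be the eigenvalues and
orthonormal eigenvectors of $F$. Let $d_{jl}$ be the distance between $x_j$
and $x_l$ on the circle.

\begin{lemma}\label{qe}
For admissible $A$,
$\displaystyle\Ex\sum_{j,l:\,d_{jl}\le\eta}|\ip{v_j}{Av_l}|^2\le CN\eta\log N$.
\end{lemma}

\begin{proof}
As usual in quantum ergodicity, we average $A$ over time. Write $\Ex_D$ for
the mean over $D$. Invariance under a common phase of $D$ gives $\Ex_D[DT]=0$.
Since $(1-\rho F)^{-1}=1+\rho DT$, it also gives
\[
Q:=\Ex_D\sum_{k\ge0}\rho^{2k}F^kAF^{-k}=A+\rho^2\Ex_D[DYD^*],
\qquad Y=TAT^* .
\]
The real part of $(1-\rho^2e^{ix})^{-1}$ is positive, and it is at least
$1/(2\eta)$ for $|x|\le\eta$. So it suffices to prove
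$\Ex|\tr A^*Q|\le CN\log N$.

Let $O$ be the off-diagonal part of $\Ex_D[DYD^*]$. The derivative of $T$ with
respect to the phase of $D_a$ is $i\rho D_aT\delta_a\delta_a^TT$. Integration
by parts in this phase gives, for $a\ne b$,
\[
O_{ab}=-\rho\,\Ex_D\big[D_a^2\bar D_bT_{aa}Y_{ab}\big]
+\rho\,\Ex_D\big[(Y_{aa}-\Ex_DY_{aa})\overline{D_bT_{ba}}\,\big].
\]
The Poincar\'e inequality on the torus gives
$\Var_DY_{aa}\le2\Ex_D\sum_b|T_{ab}|^2(|Y_{ab}|^2+|Y_{ba}|^2)$. Now use
$\|Y\|\le8\eta^{-2}$, Cauchy--Schwarz and Lemma~\ref{four}:
\[
\Ex\|O\|_{\rm HS}^2\le C\,\Ex\sum_a\big(\eta^{-4}|T_{aa}|^2+
\eta^{-2}\Var_DY_{aa}\big)
\le C\eta^{-6}\Big(N\,\Ex\sum_{a,b}|T_{ab}|^4\Big)^{1/2}\le CN .
\]

Let $y$ be the diagonal of $\Ex_DY=SQS^*$. Then $Q=A+\rho^2(\diag y+O)$, and
therefore $y=h+\rho^2M_Sy$, where $h$ is the diagonal of $S(A+\rho^2O)S^*$. We
have $\Ex\|h\|^2\le CN$. Since $M_S$ is symmetric,
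\[
\tr A^*Q=\|A\|_{\rm HS}^2+\rho^2\tr A^*O
+\rho^2\ip{(1-\rho^2M_S)^{-1}\mathbf a}{h}.
\]
The nonrandom vector $\tilde f=(1-\rho^2P^TP)^{-1}f^0$ has entries of modulus
at most $2/\eta$. By Lemma~\ref{mix} its norm is at most $C\sqrt N\log N$.
Moreover
\[
(1-\rho^2M_S)^{-1}\mathbf a-\tilde f
=(1-\rho^2M_S)^{-1}\big[\mathbf a-f^0+\rho^2(M_S-P^TP)\tilde f\,\big].
\]
By the same lemma the mean squared norm of this vector is at most
$C\eta^{-4}N^{1-\kappa}\le CN$. Cauchy--Schwarz completes the proof.
\end{proof}

By Lemma~\ref{mix} the matrices $f-\bar f$ and $W^*(f-\bar f)W$ are
admissible. This proves part (ii) of the Proposition. If we average over $f$
with independent random signs as entries, we also obtain
\begin{equation}\label{ipr}
\Ex\sum_j\big(\|v_j\|_4^4+\|Wv_j\|_4^4\big)\le CN\eta\log N .
\end{equation}

\subsection{Level dynamics generated by a block of crossings}

Put $m=\lfloor N\eta^{1/8}\rfloor$ and $\mu=m/N$. Let $\cA$ consist of the
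first $m$ sites and $\cB$ of the last $m$ sites. In this subsection $e=(a,b)$
runs over the block $\cA\times\cB$, where $c/N\le r_e^2\le C/N$. We may apply
first the crossings which do not involve $\cB$, then the block, and then the
remaining ones, which do not involve $\cA$. For a vector $v$ entering the
network put
\[
\alpha=(Wv)|_{\cA},\qquad\beta=v|_{\cB},\qquad n^2=\|\alpha\|^2+\|\beta\|^2 .
\]
Thus $\beta$ enters the block and $\alpha$ leaves it.

Let $\ell_{ab}$ and $\ell'_{ab}$ be the rows $a$ and $b$ of $W_e$, so that
$\ell_{ab}v$ and $\ell'_{ab}v$ are the amplitudes entering $e$. For fixed $b$
the $\ell_{ab}$ are different rows of one unitary partial product. The same
holds for the $\ell'_{ab}$ with fixed $a$, as one sees by ordering the block
according to $a$. Hence
\begin{equation}\label{frame}
\sum_e\ell_e^*\ell_e\le m,\qquad\sum_e\ell_e'^*\ell'_e\le m .
\end{equation}

Let $\nabla_e=(t_er_e)^{-1}\partial/\partial\varphi_e$. Differentiating $G_e$
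gives $\nabla_eW=iWK_e$ with
\begin{equation}\label{K}
K_e=e^{i\varphi_e}\ell_e^*\ell_e'+e^{-i\varphi_e}\ell_e'^*\ell_e
+\frac{r_e}{t_e}\big(\ell_e'^*\ell_e'-\ell_e^*\ell_e\big).
\end{equation}
We also put $A_0=N^{-1}\sum_e\nabla_eK_e$.

\begin{lemma}\label{block}
The following hold with overwhelming probability.
\begin{itemize}
\item[(i)] For every $v$, the vectors $(\max_b|\ell_{ab}v-\alpha(a)|)_a$ and
$(\max_a|\ell'_{ab}v-\beta(b)|)_b$ have norm at most $\mu^{1/3}n$.
\item[(ii)] $\|A_0\|\le1$.
\item[(iii)] If $\|y\|_1,\|y'\|_1\le1$, then
$|\sum_{a,b}e^{2i\varphi_{ab}}y_ay'_b|\le C\max(\|y\|,\|y'\|)\log N$.
\end{itemize}
Moreover $A_0$, set to zero where {\rm(ii)} fails, is admissible.
\end{lemma}

\begin{proof}
We use the matrix Freedman inequality \cite{T}. Suppose that a $d_1\times d_2$
matrix martingale starts at zero, that its increments $X_e$ have norm at most
$R$, and that the sums of the conditional means of $X_e^*X_e$ and of
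$X_eX_e^*$ have norm at most $\varsigma^2$. Then its norm exceeds $x$ with
probability at most $(d_1+d_2)\exp(-x^2/(2\varsigma^2+2Rx/3))$. For
$R\le CN^{-1/2}$, $\varsigma^2\le C\mu$ and $d_1,d_2\le N^2$, the norm is thus
at most $\sqrt\mu\log N$ with overwhelming probability.

(i) The crossing $e$ changes the amplitude on $b$ by
$-r_ee^{-i\varphi_e}\ell_ev+(t_e-1)\ell_e'v$. Partition $\cA$ into intervals
$I$. Consider the matrix which sends $v$ to the list, indexed by $(I,b)$, of
the total changes on $b$ during $I$. The first terms form a martingale with
increments $-r_ee^{-i\varphi_e}\delta_{(I,b)}\ell_e$, and
$\varsigma^2\le C\mu$ by \eqref{frame}. The second terms give a matrix of norm
at most $C\mu$, by Cauchy--Schwarz and \eqref{frame}. Both depend on $v$ only
through the vector $v^{\rm in}\in\mathbb C^{2m}$ which enters the block.

Apply this to the $O(\log N)$ dyadic partitions, as in the
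Rademacher--Menshov inequality. Each initial segment of $\cA$ is a union of
at most one interval from each partition. Hence the vector of maximal changes
of the amplitudes on $\cB$ has norm at most
$C\sqrt\mu\,\|v^{\rm in}\|\log^2N$. The same argument applies to $\cA$. In
particular $\|v^{\rm in}\|\le2n$, and (i) follows.

(ii) The increments of $A_0$ are
$(Nt_er_e)^{-1}(ie^{i\varphi_e}\ell_e^*\ell_e'-ie^{-i\varphi_e}\ell_e'^*\ell_e)$.
They are martingale differences, and their squares are at most
$(C/N)(\ell_e^*\ell_e+\ell_e'^*\ell_e')$. So Freedman's inequality applies
again. Since $1/N\le Cr_e^2$, the estimate \eqref{quartic} gives
$\sum_{c\ge\sqrt N}\Ex|(A_0)_{cc}|^2\le CN^{1-\kappa}$. This proves
admissibility with $f^0=0$.

(iii) Use Hoeffding's inequality and a union bound over supports and
$\frac14$-nets. With overwhelming probability, for every $k$, all submatrices
of $(e^{2i\varphi_{ab}})$ with at most $k$ rows and $k$ columns have norm at
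most $\sqrt k\log N$. Sort the entries of $y$ by modulus and split them into
groups of $k$. The norms of the groups add up to at most $\|y\|+k^{-1/2}$. Do
the same for $y'$ and take $k=\lceil\max(\|y\|,\|y'\|)^{-2}\rceil$.
\end{proof}

The matrix $\hat F=D^{1/2}SD^{1/2}$ is symmetric, unitary and conjugate to
$F$. It has a real orthonormal eigenbasis $\hat v_j$, and we take
$v_j=D^{1/2}\hat v_j$. Let $\alpha_j,\beta_j,n_j$ belong to $v_j$, and put
$k^e_{jl}=\ip{v_j}{K_ev_l}$. We collect the errors attached to $v_j$ in a
number $\zeta_j$, defined by
\begin{multline*}
\mu^2\zeta_j=\|v_j\|_4^2+\|Wv_j\|_4^2+|\ip{v_j}{A_0v_j}|\\
+\max_{l:\,d_{jl}\le\eta}\big(|\ip{\alpha_j}{\alpha_l}-\mu\delta_{jl}|
+|\ip{\beta_j}{\beta_l}-\mu\delta_{jl}|\big).
\end{multline*}
Apply Lemma~\ref{qe} to $A_0$, $W^*(1_\cA-\mu)W$ and $1_\cB-\mu$. Together
with \eqref{ipr} this gives
\begin{equation}\label{zeta}
\Ex\sum_j\zeta_j^2\le CN\eta^{1/2}\log N .
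\end{equation}

\begin{lemma}\label{cov}
On the event of Lemma~\ref{block}, the three sums
\[
\sum_e|k^e_{jl}|^2,\qquad\sum_e(k^e_{jl})^2,\qquad\sum_ek^e_{jj}k^e_{ll}
\]
equal $2\mu^2$, $2\mu^2\delta_{jl}$ and $2\mu^2\delta_{jl}$ respectively, up
to errors of modulus at most
\[
C\mu^2\big(\mu^{1/3}+(\zeta_j+\zeta_l)\log N\big)+C\gamma_{jl},\qquad
\gamma_{jl}=1_{\{d_{jl}>\eta\}}|\ip{\alpha_j}{\alpha_l}\ip{\beta_j}{\beta_l}| .
\]
Moreover $\sum_l\gamma_{jl}\le1$.
\end{lemma}

\begin{proof}
By \eqref{K} and Lemma~\ref{block}(i),
\[
k^e_{jl}=e^{i\varphi_e}\overline{\alpha_j(a)}\beta_l(b)
+e^{-i\varphi_e}\overline{\beta_j(b)}\alpha_l(a)
\]
up to an error whose $\ell^2$ norm in $e$ is at most $C\mu^{1/3}n_jn_l$. The
last term of \eqref{K} contributes only $C\sqrt\mu\,n_jn_l$ to this norm.
Therefore $\sum_ek^e_{jl}k^e_{j'l'}$ equals
\[
\ip{\alpha_j}{\alpha_{l'}}\ip{\beta_{j'}}{\beta_l}
+\ip{\beta_j}{\beta_{l'}}\ip{\alpha_{j'}}{\alpha_l}
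+O(\mu^{1/3}n_jn_ln_{j'}n_{l'}),
\]
plus two sums containing $e^{\pm2i\varphi_e}$. Those are bounded by
Lemma~\ref{block}(iii). Indeed, an entrywise product such as
$\alpha_j\alpha_{j'}$ has $\ell^1$ norm at most one and $\ell^2$ norm at most
$\|\alpha_j\|_4\|\alpha_{j'}\|_4$. Now specialize the indices and use the
definition of $\zeta_j$, which also gives
$n_j^2n_l^2\le C\mu^2(1+\zeta_j+\zeta_l)$. The last claim follows from
Cauchy--Schwarz, because the $v_l$ are orthonormal.
\end{proof}

We use the following case of the bulk convergence criterion of Bourgade and
Huang \cite[Sect.~1.1]{BH}. Let $g=g_N$ be random Nevanlinna functions whose
representing measures are locally finite counting measures, and let $g(w)$
have finite moments of all orders for nonreal $w$. Suppose that for every
$k\ge0$, uniformly for $w,w_1,\dots,w_k$ in compact subsets of
$\mathbb C\setminus\mathbb R$,
\begin{equation}\label{loop}
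\Ex\Big[\big(g'(w)+g(w)^2+1\big)\prod_{i=1}^kg(w_i)
+2\sum_{i=1}^k\partial_{w_i}\frac{g(w)-g(w_i)}{w-w_i}\prod_{i'\ne i}g(w_{i'})
\Big]\longrightarrow0 .
\end{equation}
Then the counting measures converge in law, in the vague topology, to
${\rm Sine}_1$ with intensity $1/\pi$.

\begin{proof}[Proof of part (i) of the Proposition]
Let $\xi_j=Nx_j/2$ with $x_j\in(-\pi,\pi]$, and put
\[
c_w(\xi)=\frac1N\cot\frac{\xi-w}N,\qquad g(w)=\sum_jc_w(\xi_j),\qquad
\Phi=\prod_{i=1}^kg(w_i).
\]
Then $g$ is a Nevanlinna function generated by the periodic configuration in
the Proposition, and $|g(w)|\le C_wN$. We verify \eqref{loop}. Constants may
now depend on $k$ and on the compact set.

\emph{Motion of the levels.} With $\hat K=D^{-1/2}K_eD^{1/2}$ we have
$\nabla_e\hat F=i\hat F\Gamma$, where
\[
\Gamma=\hat K+\hat F^{-1}\hat K^T\hat F,\qquad
\nabla_e\Gamma=\nabla_e\hat K+\hat F^{-1}(\nabla_e\hat K)^T\hat F
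+i[\hat F^{-1}\hat K^T\hat F,\hat K].
\]
Write $x_{jl}=x_j-x_l$. Since the eigenbasis is real,
$\Gamma_{jl}=k^e_{jl}+e^{-ix_{jl}}\overline{k^e_{jl}}$. Perturbation theory
gives $\nabla_ex_j=\Gamma_{jj}=2k^e_{jj}$ and
$\nabla_e^2x_j=(\nabla_e\Gamma)_{jj}+\sum_{l\ne j}|\Gamma_{jl}|^2\cot(x_{jl}/2)$.
Summing over the block we get
\begin{multline}\label{second}
\sum_e\nabla_e^2x_j=2N\ip{v_j}{A_0v_j}
+2\sum_{l\ne j}\sum_e\Im\big(e^{ix_{jl}}(k^e_{jl})^2\big)\\
+2\sum_{l\ne j}\cot\frac{x_{jl}}2\sum_e
\Big(|k^e_{jl}|^2+\Re\big(e^{ix_{jl}}(k^e_{jl})^2\big)\Big).
\end{multline}

\emph{Integration by parts.} Abbreviate $c_j=c_w(\xi_j)$, $c_j'=c_w'(\xi_j)$
and $\partial_l=\partial/\partial\xi_l$. The quantity
$J_e=\sum_jc_j\nabla_ex_j$ is the trace of $\Gamma$ times a rational function
of $\hat F$ with no pole on the circle. So it is a smooth function of the
phases. The event $\mathcal E_N$ does not involve the $\varphi_e$. Hence the
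following expression has mean zero conditionally on $\mathcal E_N$:
\begin{equation}\label{ibp}
\sum_e\nabla_e(J_e\Phi)=\Phi\sum_{j,e}c_j\nabla_e^2x_j
+2N\Phi\sum_{j,e}c_j'(k^e_{jj})^2
+2N\sum_{j,l,e}c_jk^e_{jj}k^e_{ll}\,\partial_l\Phi .
\end{equation}

\emph{The main term.} Insert \eqref{second} and the main terms of
Lemma~\ref{cov}, and leave out $A_0$. The addition formula for the cotangent
gives
\begin{equation}\label{cot}
c_j'=-(N^{-2}+c_j^2),\qquad
\frac{c_j-c_l}N\cot\frac{x_{jl}}2=-(N^{-2}+c_jc_l).
\end{equation}
With these identities \eqref{ibp} becomes $4N\mu^2$ times
\[
\Phi\Big(\sum_{j\ne l}\frac{c_j}N\cot\frac{x_{jl}}2+\sum_jc_j'\Big)
+\sum_jc_j\partial_j\Phi
=-\frac12\big(g'(w)+g(w)^2+1\big)\Phi+\sum_jc_j\partial_j\Phi .
\]
The same formula gives
\[
\sum_jc_j\,\partial_jg(w_i)=-\partial_{w_i}\sum_jc_w(\xi_j)c_{w_i}(\xi_j)
=-\partial_{w_i}\Big[\frac{g(w)-g(w_i)}N\cot\frac{w-w_i}N\Big].
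\]
So the main term is $-2N\mu^2$ times the integrand of \eqref{loop}, with
$N^{-1}\cot(z/N)$ in place of $1/z$ at $z=w-w_i$. The difference of these two
functions is $O(N^{-2})$ on compact sets, and so is its derivative.

\emph{The errors.} Put $\varpi_j=1/(1+|\xi_j|)$ and $\Omega=1+\sum_j\varpi_j$.
Each of $|c_j|$, $|c_j'|$ and $1/N$ is at most $C\varpi_j$. Also
$|\Phi|\le C\Omega^k$ and $|\partial_l\Phi|\le C\varpi_l\Omega^k$. The
coefficient of the cotangent in \eqref{second} is symmetric in $j,l$. After
symmetrization, \eqref{cot} shows that it enters \eqref{ibp} with a factor of
modulus at most $CN\varpi_j\varpi_l\Omega^k$. The same bound holds for the
factor of every other sum over $e$ that is covered by Lemma~\ref{cov}.

If $d_{jl}>\eta$, then $\min(\varpi_j,\varpi_l)\le C/(N\eta)$. So the total
error, divided by $N\mu^2$, is at most
\[
C\Omega^{k+2}\Big(\mu^{1/3}+\log N\sum_j\zeta_j\varpi_j+\frac1{N\eta\mu^2}\Big).
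\]
This includes the term with $A_0$ and the replacement of the cotangent by
$1/z$.

By Lemma~\ref{count}, with overwhelming probability every unit interval
contains at most $\log N$ of the $\xi_j$. Then $\Omega\le C\log^2N$. A common
phase of $D$ rotates the spectrum and leaves the $\zeta_j$ unchanged.
Averaging over this phase and using \eqref{zeta}, we obtain
\[
\Ex\sum_j\zeta_j\varpi_j\le\frac{C\log N}N\,\Ex\sum_j\zeta_j
\le C\eta^{1/4}\log^2N .
\]
On the exceptional events both \eqref{ibp} and the main term are bounded by a
power of $N$, since they can be written with resolvents at distance at least
$c/N$ from the unit circle. Thus the error has mean modulus $O(N^{-c})$.
Conditioning on $\mathcal E_N$ multiplies this by a bounded factor. This
proves \eqref{loop}.
\end{proof}

\subsection{Return to the Hamiltonian}

\begin{proof}[Proof of the Theorem]
Since $\det W=1$, Lemma~\ref{reduction} shows that the $N$ eigenphases of
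$F_\hbar$ advance in total by $2\pi\bar nL+o(1)$ when $s$ goes from $0$ to
$L$. Each of them is increasing. Its number of passages through
$2\pi\mathbb Z$ therefore differs by less than one from its advance divided
by $2\pi$. This proves (c).

Let $\Xi(\Theta)$ be the configuration of the points $\pi\bar ns$ with
$\det(1-F(\Theta+s\tau))=0$, counted with multiplicity. The eigenphases move
with positive speed, so $\Xi(\Theta)$ is continuous in $\Theta$. For the same
reason Lemma~\ref{reduction} gives
\[
X(\Xi_\hbar(E'+\hbar s))=X(\Xi(\Theta+s\tau))+o(1)
\]
uniformly for bounded $s$. The window $I_\hbar$ is much longer than $\hbar$.
So we may insert an average over $s\in[0,L]$ into $\langle X\rangle_\hbar$,
and let $L\to\infty$ after $\hbar\to0$.

In case (Q) the components of $\tau$ are rationally independent, because $E$
is nonresonant. By the Kronecker--Weyl theorem the average over $s$ tends to
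the mean over the torus, uniformly in $\Theta$. Thus
$\langle X\rangle_\hbar\to\Ex\,X(\Xi(\Theta))$.

In case (L) the line $\mathbb R\tau$ is dense in the subtorus
$\theta_1=\dots=\theta_N$. The average over $s$ tends uniformly to a continuous
function $\bar X$, the conditional mean of $X(\Xi(\Theta))$ given the
differences $\theta_j-\theta_1$. In the integral over $1/\hbar$ we may
likewise insert an average over $\sigma$. Along $\tau'$ the differences move
with the rationally independent speeds $2\pi(\eps_1-\eps_j)$. Hence
\[
\limsup_{K\to\infty}\frac1K\int_K^{2K}
\big|\langle X\rangle_{1/y}-\langle X\rangle_{\rm GOE}\big|\,dy
\le\Ex\,\big|\bar X-\langle X\rangle_{\rm GOE}\big| .
\]

Now let $N\to\infty$. By \eqref{speed}, $\Xi(\Theta)$ arises from the
configuration in the Proposition on multiplying each point by a factor
$-1+O(N/\sqrt E)$. Since ${\rm Sine}_1$ is symmetric under reflection,
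$\Xi(\Theta)$ converges to it in law. By Lemma~\ref{count} all moments of
$X(\Xi(\Theta))$ are bounded. Therefore
$\Ex\,X(\Xi(\Theta))\to\langle X\rangle_{\rm GOE}$, also after conditioning on
events $\mathcal E_N$ as in the Proposition. Suppose that for some $\delta>0$
one of the events $\pm(\bar X-\langle X\rangle_{\rm GOE})>\delta$ had
probability bounded away from zero along a subsequence. Conditioning on it
would give a contradiction. Hence
$\Ex|\bar X-\langle X\rangle_{\rm GOE}|\to0$. This settles the first term of
$\mathcal D_N$ in both cases.

For the second term, let $s_n(\nu)$ be the eigenvalues of $(H'-E')/\hbar$ at
$\sigma=0$. Then $s_n'(0)=z_n$, and $|s_n''|$ is at most $2$ divided by the
distance to the nearest other eigenvalue. At a simple root of the limiting
equation, the uniform convergence in Lemma~\ref{reduction} therefore implies
convergence of the first derivative. So
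$z_n=-\partial_\nu x/\partial_sx+o(1)$ there.

The set of $\Theta$ with a multiple root in $0\le s\le1$ is closed. It has
measure zero, because by Lemma~\ref{count} two roots lie in a given interval of
length $\delta$ with probability $O(\delta^2)$. The sum of
$(\partial_\nu x/\partial_sx+\bar f)^2$ over the roots in $[0,1]$ is thus a
Riemann integrable function of $\Theta$, and the averaging above applies to
it. The measure on the torus is invariant under the flow and under a common
shift of the $\theta_j$. Hence the second term of $\mathcal D_N$ tends to
\[
\frac1{\bar n}\,\Ex\sum_j\frac{\partial_sx_j}{2\pi}
\Big(\frac{\partial_\nu x_j}{\partial_sx_j}+\bar f\Big)^2 ,
\]
in case (L) after the average over $1/\hbar$. By \eqref{speed} and part (ii)
of the Proposition this is $O(N^{-c}+N^2/E)$. This proves (a) and (b).
\end{proof}

\section{Conclusions}

\begin{enumerate}
\item The passage from incipient to fully developed quantum chaos anticipated
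in \cite{SE} does take place. One vibration and harmonic wells suffice, and no
disorder has to be put into the Hamiltonian. The spacing distribution and the
correlation functions of all orders converge to those of the GOE. At the same
time the occupation of any prescribed group of sites ceases to distinguish
between eigenstates. At fixed $N$ the number variance is bounded, so in this
regime the chaos remains incipient for every finite number of sites.

\item The effect is due to the nonadiabatic transitions. The adiabatic
approximation sets $t_e=0$ in \eqref{F}. The matrix $F$ is then diagonal with
independent uniform phases, and its statistics tend to those of a Poisson
process. The same is true for uncoupled sites, $r_e=0$. Every fixed $\lambda$
between these two limits gives the GOE. The proof for the network uses the
couplings only through two-sided bounds of the form \eqref{lz}.

\item The theorem concerns the limit $\hbar\to0$ followed by $N\to\infty$,
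with $V$ of order $\sqrt\hbar$ and energies far above all crossings. It does
not say how small $\hbar$ must be for a given $N$, nor how fast the statistics
converge in $N$. The motion behind it is a random hopping between the wells,
not a chaotic Hamiltonian flow. The result therefore does not settle the
conjecture of Bohigas, Giannoni and Schmit \cite{BGS} for such flows. We also
leave open where the crossovers to Poisson statistics lie when $\lambda$
varies with $N$.
\end{enumerate}

\end{document}
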